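\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\La}{\Lambda}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Arm}{\mathrm{Arm}}
\newcommand{\Bin}{B_{\rm in}}
\newcommand{\Bout}{B_{\rm out}}
\newcommand{\lra}{\leftrightarrow}

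\title{Rotational invariance in near-critical planar lattice models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the random-cluster model on the square lattice with cluster-weight $1\le q\le4$ is rotationally invariant at large scales, uniformly in the edge-weight $p\in[0,1]$. This was known at $p=p_c$; the new statement covers the whole near-critical window. We deduce that the correlation length becomes isotropic, and the Wulff crystal round, as $p\nearrow p_c$. This proves a conjecture stated by Manolescu and Mohanarangan, and applies to the Potts models with three and four colours. We also show that convergence of the critical model implies convergence of the near-critical one.
\end{abstract}

\section{Introduction}

\subsection{Motivation}

The renormalisation group predicts that a lattice model forgets the orientation of its lattice as soon as its correlation length is large. The prediction concerns the critical point, but also the scaling window around it, where the limit is massive and no longer conformally invariant.

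For the planar random-cluster model with $1\le q\le4$, rotational invariance at the critical point was proved by Duminil-Copin, Kozlowski, Krachun, Manolescu and Oulamara \cite{DKKMO}. Much more is now known there. Hansen and Manolescu \cite{HM} extended the accompanying universality theorem, Averous, Duminil-Copin, He, Lammers and Manolescu \cite{ADHLM} proved conformal invariance for $q=4$, and the preprint \cite{OAa} announces convergence to the conformal loop ensemble for all $1\le q\le 4$.

Less is known away from $p_c$. For site percolation on the triangular lattice, Garban, Pete and Schramm \cite{GPS13,GPS18} constructed a rotationally invariant near-critical limit, and Duminil-Copin \cite{DC13} deduced that the Wulff crystal becomes round. The case $q=2$ is exactly solvable off criticality; see \cite{MW}, and \cite{OAb} for interfaces. Manolescu and Mohanarangan \cite{MM} proved that the Wulff crystal becomes round along the line $p=p_c(q)$, $q\searrow4$. They conjecture the same for fixed $q\in[1,4]$ and $p\nearrow p_c$, and point out two obstacles: the star-triangle transformation fails for $p\ne p_c$, and the approach of \cite{GPS18} has not been adapted to $q>1$.

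In this paper we remove the assumption $p=p_c$ from the theorem of \cite{DKKMO}, in the topology of quad crossings, and we prove this conjecture.

\subsection{Definitions: the model and the space of crossings}

The random-cluster measure on a finite graph $G\subset\Z^2$ with boundary conditions $\xi$ is
\[
\phi^\xi_{G,p}[\omega]\ \propto\ \big(\tfrac p{1-p}\big)^{|\omega|}q^{k(\omega^\xi)},
\]
where $|\omega|$ counts the open edges and $k(\omega^\xi)$ the clusters after wiring according to $\xi$. We write $1$ and $0$ for wired and free boundary conditions, and refer to \cite{Gri} for background. Throughout, $q\in[1,4]$ is fixed. There is then a unique infinite-volume measure $\phi_p$, and $p_c=\sqrt q/(1+\sqrt q)$. We set $\phi=\phi_{p_c}$, and write $\phi_{p,\mathbb L}$ for the measure on a rescaled and rotated copy $\mathbb L$ of $\Z^2$.

A \emph{quad} is a homeomorphism $Q$ from $[0,1]^2$ into the plane. The event $\cC(Q)$ is that an open path in the image of $Q$ joins the images of the left and right sides. Following Schramm and Smirnov \cite{SS}, a configuration is identified with the set of quads it crosses. These sets belong to a compact metrisable space, and $d_{\rm SS}$ denotes the Prokhorov distance between laws on this space.

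We use the following facts from \cite{SS}. The events $\cC(Q)$ are closed and generate the Borel $\sigma$-algebra. Extend $Q$ to a homeomorphism of the plane, and let $Q^h$ be its restriction to $[h,1-h]\times[-h,1+h]$. Then $\cC(Q^h)$ lies in the interior of $\cC(Q^{h'})$ for $h<h'$, and it decreases to $\cC(Q)$ as $h\searrow0$. In particular, for any given law, all but countably many of the $\cC(Q^h)$ are continuity sets.

\subsection{Rotational invariance for all edge-weights}

Our main result is the following.

\begin{theorem}[Rotational invariance, uniformly in $p$]\label{thm:main}
Fix $q\in[1,4]$. Then
\[
\lim_{\delta\to0}\ \sup_{p\in[0,1]}\ \sup_{\alpha\in[0,2\pi]}\ d_{\rm SS}\big(\phi_{p,\delta\Z^2},\,\phi_{p,e^{i\alpha}\delta\Z^2}\big)=0.
\]
\end{theorem}

The case $p=p_c$ is \cite[Theorem 1.2]{DKKMO}, which we use as an input. The new content is the regime in which the correlation length is of order $1/\delta$.

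For $p<p_c$, the inverse correlation length is the norm
\[
\tau_p(x):=-\lim_{n\to\infty}\tfrac1n\log\phi_p[0\lra\lfloor nx\rfloor],
\]
and the Wulff crystal is $\mathcal W_p:=\{y:\langle y,x\rangle\le\tau_p(x)\text{ for all }x\}$.

\begin{corollary}[The Wulff crystal becomes round]\label{cor:wulff}
Fix $q\in[1,4]$. Then
\[
\lim_{p\nearrow p_c}\ \frac{\max_{|u|=1}\tau_p(u)}{\min_{|u|=1}\tau_p(u)}=1 .
\]
Equivalently, $\mathcal W_p$, normalised to have area $\pi$, converges to the unit disc.
\end{corollary}

By convex duality, the point-to-hyperplane decay rate also becomes isotropic. This gives both parts of the conjecture in \cite[Section 1.3]{MM}. The limit $p\nearrow p_c$ is needed, since $\mathcal W_p$ is a disc for at most countably many $p$ \cite{DG}.

\subsection{The near-critical scaling limit}

The same proof transfers the existence of a scaling limit from the critical point to the whole window.

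\begin{theorem}[Near-critical scaling limit]\label{thm:limit}
Fix $q\in[1,4]$ and assume that $\phi_{p_c,\delta\Z^2}$ converges for $d_{\rm SS}$ as $\delta\to0$. Then there exist a positive function $s(\delta)$, an exponent $\iota\in(0,2)$ and laws $(\mu_\lambda)_{\lambda\in\mathbb R}$ such that
\[
\phi_{p,\delta\Z^2}\longrightarrow\mu_\lambda\qquad\text{whenever }\delta\to0\text{ and }(p-p_c)/s(\delta)\to\lambda .
\]
Each $\mu_\lambda$ is rotationally invariant, its image under $z\mapsto xz$ is $\mu_{x^{\iota-2}\lambda}$ for $x>0$, and $\mu_\lambda\ne\mu_0$ for $\lambda\ne0$.
\end{theorem}

The hypothesis is the quad-crossing form of the convergence announced in \cite{OAa}; see \cite[Section 2.3]{GPS13} for the passage from loops to quads. Theorem~\ref{thm:main} and Corollary~\ref{cor:wulff} do not rely on it.

\begin{remark}
At $p_c$, the theorem of \cite{DKKMO} also gives a polynomial rate for the loop distance. We obtain no rate, and we work only with $d_{\rm SS}$. We also do not prove conformal covariance of $(\mu_\lambda)$.
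\end{remark}

\subsection{Applications to the Potts model}

For $q\in\{2,3,4\}$ and $\beta<\beta_c$, the Edwards--Sokal coupling identifies the spin-spin correlation of the Potts model with $\phi_p[0\lra x]$ for some $p<p_c$. Corollary~\ref{cor:wulff} therefore shows that the correlation length of the Potts model becomes isotropic as $\beta\nearrow\beta_c$. By duality, so does the surface tension as $\beta\searrow\beta_c$. These statements are new for $q=3$ and $q=4$.

\subsection*{Structure of the paper}

The idea is to replace the change from $p_c$ to $p$ by a Poisson cloud of small macroscopic open discs in the critical model. Such a cloud does not see the orientation of the lattice.

Section~\ref{sec:prelim} collects the known estimates that we use. Section~\ref{sec:ratio} proves that all local defects have the same effect at large distance, up to a scalar. Section~\ref{sec:scale} uses this to exchange defects of one size for defects of another size. Theorems~\ref{thm:main} and~\ref{thm:limit} are proved in Section~\ref{sec:proofs}, and Corollary~\ref{cor:wulff} in Section~\ref{sec:wulff}.

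Several ideas are borrowed. Combining a ratio limit theorem with a mesoscopic approximation is the strategy of \cite{GPS13,GPS18} for $q=1$. For $q>1$ pivotal edges no longer govern the model, and we rely on the mixing rate of Duminil-Copin and Manolescu \cite{DM}; our barriers are a variant of their double flower domains. The contraction argument is of Doeblin type. Section~\ref{sec:scale} combines Lindeberg's replacement method with sprinkling in the spirit of \cite{AG}. Section~\ref{sec:wulff} follows the plan of \cite{DC13}, with a coarse-graining as in \cite{CIV}.

\section{Preliminaries}\label{sec:prelim}

Constants $c,C>0$ may change from line to line. We write $\La_r=[-r,r]^2\cap\Z^2$, $\La_r(x)=x+\La_r$ and $\osc f=\max f-\min f$. The letter $e$ denotes a fixed edge at the origin.

\subsection{Monotonicity}

We use the FKG inequality, the comparison between boundary conditions and the spatial Markov property without comment. The letter $\psi$ denotes a random-cluster measure whose edge-weights may depend on the edge. For a set $D$ of edges, $\psi^D$ is obtained by forcing the edges of $D$ to be open. A subset of the plane is identified with the set of edges meeting it. If $U$ has bounded complement, $\phi_p^U$ is thus a finite-volume measure.

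If $G,H$ are increasing and $S$ is a set of edges, then $\psi[H\mid\omega_S]$ is increasing, and conditional FKG gives
\begin{equation}\label{eq:cov}
\Cov_\psi(G,H)\ge\Cov_\psi\big(G,\psi[H\mid\omega_S]\big)\ge0 .
\end{equation}
Suppose that an increasing event $E$ forces an open circuit in an annulus. Reveal the innermost such circuit and its interior. Conditionally on $E$, the remaining edges then dominate the measure with wired boundary conditions on the circuit. We call this argument, and its outermost and dual versions, \emph{exploring the circuit}.

\subsection{Crossing estimates and the mixing rate}

Let $L(p)$ be the first scale at which the $\phi_p$-probability of crossing a square leaves $[\delta_0,1-\delta_0]$, where $\delta_0$ is the small constant fixed in \cite{DM}. We have $L(p_c)=\infty$. Below the scale $L(p)$, the \emph{RSW property} holds \cite[Section 2]{DM}: a tube of fixed shape is crossed by an open path, and also by a dual path, with probability at least $c$, whatever the configuration outside a proportional neighbourhood of the tube.

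Let $A_4(r,R)$ be the event that two distinct clusters of $\La_R\setminus\La_r$ cross this annulus. Define
\[
\Delta(R):=\begin{cases}\phi^1_{\La_R,p_c}[\omega_e]-\phi^0_{\La_R,p_c}[\omega_e]&\text{if }q>1,\\ \phi[e\text{ has four alternating arms to }\partial\La_R]&\text{if }q=1,\end{cases}
\]
and $\Delta(r,R):=\Delta(R)/\Delta(r)$.

\begin{theorem}[\cite{Kes,Nol} for $q=1$; \cite{DM} for $q>1$]\label{thm:known}
For $p$ in a neighbourhood of $p_c$ and $2\le 2r\le R\le L(p)$,
\begin{gather}
c\,(r/R)^{2-c}\le\Delta(r,R)\le C(r/R)^c,\qquad \Cov_\phi(\cC(\La_R),\omega_e)\asymp\Delta(R),\label{eq:delta}\\
\phi_p[A_4(r,R)]\le\begin{cases}C\Delta(r,R)&\text{if }q=1,\\ C(r/R)^c\Delta(r,R)&\text{if }q>1.\end{cases}\label{eq:four}
\end{gather}
For any boundary conditions $\xi$ and any non-empty event $A$ depending on $\La_r$,
\begin{equation}\label{eq:mix}
c\le\frac{\phi^\xi_{\La_R,p}[A]}{\phi_p[A]}\le C\qquad\text{and}\qquad\Big|\frac{\phi^\xi_{\La_R,p}[A]}{\phi_p[A]}-1\Big|\le C\Delta(r,R).
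\end{equation}
Finally, for $p\ne p_c$ in the first estimate, and for $p<p_c$ and $n\ge L(p)$ in the second,
\begin{equation}\label{eq:L}
|p-p_c|\,L(p)^2\Delta(L(p))\asymp1,\qquad \phi_p[\La_n\lra\partial\La_{2n}]\le Ce^{-cn/L(p)}.
\end{equation}
\end{theorem}

For $q>1$, see Theorems 1.3 and 1.6, Proposition 1.8 and Sections 1.4 and 2 of \cite{DM}. Estimate \eqref{eq:four} is Theorem 1.6(iv) there, written in annulus form using the quasi-multiplicativity of the four-arm probability and its stability below $L(p)$.

\subsection{The influence of a box}

Let $\zeta_r=\zeta_r(\omega)$ be the partition of $\partial\La_r$ induced by the open edges of $\La_r$. Let $\cZ_r$ be the set of its possible values, ordered so that coarser partitions are larger. Given the edges of $\La_r$, the law of the other edges depends only on $\zeta_r$, and is increasing in it.

Call $F$ \emph{regular in $\La_R$} if it is an increasing function of $\zeta_R$ and of the edges outside $\La_R$. It is then regular in all smaller boxes. Its \emph{influence} is
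\[
I_R(F):=\osc\,\psi[F\mid\zeta_R]=\psi[F\mid\La_R\text{ open}]-\psi[F\mid\La_R\text{ closed}].
\]

\begin{lemma}\label{lem:norm}
Suppose that $\psi$ has weight $p$ in $\La_R$, and that $1\le r\le R\le L(p)$. For any function $f$ on $\cZ_R$,
\[
\osc\,\psi[f(\zeta_R)\mid\zeta_r]\le C\Delta(r,R)\osc f .
\]
\end{lemma}

\begin{proof}
Assume that $R\ge16r$ and $\osc f=1$. Unless $A_4(\ell,R/2)$ occurs, the edges of $\La_\ell$ have no effect on $\zeta_R$. For $q=1$ the lemma then follows from \eqref{eq:four}.

For $q>1$, let $\ell_i=2^ir$, and choose $n$ with $R/8<\ell_n\le R/4$. Set $f_0=f$, and for $i\ge1$ let $f_i$ be the value of $f$ after opening $\La_{\ell_i}$. Then $|f_{i+1}-f_i|\le\mathbf 1_{A_4(\ell_{i+1},R/2)}$, and for $i\ge1$ this difference does not depend on the edges of $\La_{\ell_i}$. By \eqref{eq:mix} and \eqref{eq:four}, for $0\le i<n$,
\[
\osc\,\psi[f_{i+1}-f_i\mid\zeta_r]\le C\Delta(r,\ell_i)\,(\ell_i/R)^c\Delta(\ell_i,R)=C(\ell_i/R)^c\Delta(r,R).
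\]
Also $\osc\psi[f_n\mid\zeta_r]\le C\Delta(r,R)$ by \eqref{eq:mix}. Summing over $i$ concludes the proof.
\end{proof}

\begin{lemma}\label{lem:onesided}
Suppose that $\psi$ has weight $p$ in $\La_{2R}$, that $4\le2R\le L(p)$, and that $F$ is regular in $\La_{2R}$. Then $I_R(F)\le C(\psi^{\La_{2R}}[F]-\psi[F])$.
\end{lemma}

\begin{proof}
Let $E$ be the existence of a dual circuit in $\La_{2R}\setminus\La_R$, so that $\psi[E]\ge c$. Exploring the circuit gives $\psi[F\mid E]\le\psi[F\mid\La_R\text{ closed}]$, while $\psi[F\mid E^c]\le\psi^{\La_{2R}}[F]$. Hence
\[
c\,\big(\psi[F]-\psi[F\mid\La_R\text{ closed}]\big)\le\psi^{\La_{2R}}[F]-\psi[F].
\]
The remaining part $\psi^{\La_R}[F]-\psi[F]$ is bounded by monotonicity.
\end{proof}

\section{A ratio limit theorem for local defects}\label{sec:ratio}

This section concerns only the critical model. Its goal is the following statement.

\begin{theorem}\label{thm:ratio}
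There exists a function $a\ge0$ on finite sets of edges, invariant under the symmetries of $\Z^2$, with $a(\{e\})=1$ and $a(D)\asymp1/\Delta(\rho)$ for discs $D$ of radius $\rho\ge8$, such that the following holds. If $\psi$ has weight $p_c$ in $\La_R$, $F$ is regular in $\La_R$, and $D\subset\La_r$ with $1\le r\le R$, then
\[
\Big|\psi^D[F]-\psi[F]-a(D)\big(\psi^e[F]-\psi[F]\big)\Big|\le C(r/R)^c\Delta(r,R)\,I_R(F).
\]
\end{theorem}

Write $\phi_\zeta$ for the law of the edges outside $\La_r$ given $\zeta_r=\zeta$. For a function $f$ on $\cZ_R$, set
\[
T_{r,R}f(\zeta):=\phi_\zeta[f(\zeta_R)],\qquad\gamma(f):=\phi^e[f]-\phi[f],\qquad\|f\|:=\Delta(R)\osc f .
\]
The operators $T$ form a semigroup and preserve increasing functions. Moreover $\gamma(Tf)=\gamma(f)$, and $\gamma\ge0$ on increasing functions. By Lemma~\ref{lem:norm}, there is $K_0\ge1$ such that
\begin{equation}\label{eq:K0}
\|T_{r,R}f\|\le K_0\|f\|\qquad\text{and}\qquad|\gamma(f)|\le K_0\|f\|.
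\end{equation}
We will show that $T_{r,R}$ is asymptotically of rank one. The mechanism is that, with positive probability, the inside and the outside of an annulus communicate through a single bit.

\subsection{Barriers}

Fix a large $r$. In this subsection and the next, subsets of the plane are described in units of $r$.

Let $\Sigma$ be the set of edges with both endpoints in $\{10\le|z|\le11\}$. The other edges are \emph{inner} or \emph{outer}. A cluster of a configuration $\sigma$ on $\Sigma$ is \emph{crossing} if it touches both inner and outer edges. For $k\in\{0,1,2,3\}$, set
\[
V_k=\{9\le|z|\le12,\ |\arg z-\tfrac{k\pi}2|\le0.1\},\qquad N_k=\{8\le|z|\le13,\ |\arg z-\tfrac{k\pi}2|\le0.2\}.
\]
Let $\Arm_k$ be the event that $V_k$ is crossed radially, by an open path for even $k$ and by a dual path for odd $k$. Choose $c_0>0$ such that $\Arm_k$ has probability at least $2c_0$ for all boundary conditions on $N_k$.

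\begin{definition}
A configuration $\sigma$ on $\Sigma$ is \emph{$k$-good} if $\phi^\xi_{N_k,p_c}[\Arm_k\mid\omega=\sigma\text{ on }\Sigma\cap N_k]\ge c_0$ for all $\xi$. It is a \emph{barrier} if it is $k$-good for every $k$ and has exactly two crossing clusters, contained in $\{|\arg z|\le0.7\}$ and $\{|\arg(-z)|\le0.7\}$ respectively. Let $\cG$ be the event that $\omega_\Sigma$ is a barrier.
\end{definition}

\begin{lemma}\label{lem:barrier}
For $r$ large enough, $\phi[\cG]\ge c$.
\end{lemma}

\begin{proof}
Being $k$-good is increasing for even $k$ and decreasing for odd $k$, and needs only to be checked for the least favourable $\xi$. Under that $\xi$ it has probability at least $c_0$, by Markov's inequality. The same bound therefore holds given any configuration outside $N_k$.

By RSW and FKG, the following hold together with probability at least $c$, for both $k=0$ and $k=2$. Angles are measured from $k\pi/2$.
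\begin{itemize}
\item The configuration is $k$-good.
\item There are open radial crossings of $\Sigma$ at angles in $[0.3,0.4]$ and in $[-0.4,-0.3]$. We call them bars.
\item An open path in $\Sigma$ runs from angle $-0.5$ to angle $0.5$, and so joins the two bars.
\item There are dual radial crossings of $\Sigma$ at angles in $[0.6,0.7]$ and in $[-0.7,-0.6]$.
\end{itemize}
Reveal the two clusters $\mathsf C_0,\mathsf C_2$ of $\omega_\Sigma$ containing the bars, together with the edges of $\Sigma\cap(N_0\cup N_2)$. Conditionally on these, the configuration is $1$-good with probability at least $c_0$, and likewise $3$-good.

Let $\Sigma'$ be the part of $\Sigma$ at angle at least $0.25$ from the real axis. A third crossing cluster would lie between a bar of $\mathsf C_0$ and a bar of $\mathsf C_2$, hence in $\Sigma'$. The edges of $\Sigma'$ not incident to $\mathsf C_0\cup\mathsf C_2$ are dominated by $\phi^1_{\Sigma',p_c}$. With probability at least $c$, the dominating configuration has a dual path along each half of $\Sigma'$, ending at angle $0.28$ from the real axis on both sides. These paths exclude a third crossing cluster.

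The last three events are decreasing, so FKG for the conditional measure concludes the proof.
\end{proof}

Given a barrier $\sigma$, let $\Bin$ be the event that its two crossing clusters are connected using $\sigma$ and the inner edges. Define $\Bout$ in the same way with the outer edges. We will use two properties.
\begin{itemize}
\item[(P1)] Given $\omega_\Sigma=\sigma$, the inner and outer edges have the law of two independent random-cluster configurations, reweighted by $q^{\mathbf 1_{\Bin\cap\Bout}}$. This follows by counting clusters.
\item[(P2)] Say that a path \emph{joins} $\Arm_k$ if $\Arm_k$ occurs and the path crosses $V_k$ from side to side. If an open path of inner edges joins $\Arm_0$ and $\Arm_2$, then $\Bin$ occurs. If an inner dual path joins $\Arm_1$ and $\Arm_3$, then $\Bin$ fails. The same holds for outer paths and $\Bout$.
\end{itemize}

\subsection{Sensitivity to a barrier}

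The next lemma is the key step for $q>1$. It says that an increasing function which distinguishes open circuits from dual ones is correlated with the bit carried by a barrier.

Let $\sigma$ be a barrier, and let $\psi$ be $\phi[\,\cdot\mid\sigma]$ or $\phi_\zeta[\,\cdot\mid\sigma]$ with $\zeta\in\cZ_r$. Let $(B,\mathbb A)$ be either $(\Bin,\{3<|z|<7\})$ or $(\Bout,\{15<|z|<37\})$. For an increasing function $G$, set
\[
W:=\inf_E\psi[G\mid E],\qquad W^*:=\sup_{E^*}\psi[G\mid E^*].
\]
Here $E$ ranges over increasing events that force an open circuit around $0$ in $\mathbb A$, and $E^*$ over decreasing events that force a dual one. Both are required to depend on finitely many edges, all outside $\La_{2r}$.

\begin{lemma}\label{lem:sens}
For every $\theta>0$ there exists $c_\theta>0$ such that, for $r$ large enough and every increasing $G$ with values in $[0,1]$,
\[
\Cov_\psi(G,B)\ge c_\theta\,(W-W^*-2\theta).
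\]
\end{lemma}

\begin{proof}
We prove that $\Cov_\psi(G,\Bin)\ge c_\theta(W-\psi[G]-\theta)$. The proof uses only goodness, RSW, FKG and (P2). Exchanging primal and dual therefore gives the same bound with $\psi[G]-W^*$ in place of $W-\psi[G]$, and we add the two bounds. For $\Bout$, apply the inversion $z\mapsto110/\bar z$ to all the regions below.

\emph{A ring with a small gap.} Fix a small $\kappa>0$ and a large integer $n$. Let $\beta(z)\in[0,\pi]$ be the angle between $z$ and $-i$. For $0\le j\le n$, set
\[
\mathsf R_j:=\big\{z:\ \big||z|-5\big|\le\kappa(1+j/n),\ \beta(z)\ge3\kappa\big\},
\]
and let $O_j$ be the event that an open path in $\mathsf R_j$ connects its two ends. These events increase with $j$, so we may fix $j<n$ with $\psi[O_{j+1}\setminus O_j]\le1/n$.

Link $N_0$ to the right end of the ring by a tube of width $\kappa/10$. It follows the real axis down to radius $7$, then the circle of radius $7$ until $\beta=2\kappa$, then a ray down to radius $5$, and finally the circle of radius $5$ into $\mathsf R_0$. Link $N_2$ to the left end by the mirror image. Let $S$ be the union of $N_0$, $N_2$, the two tubes and $\mathsf R_j$, and set
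\[
X:=\psi[\Bin\mid\omega_S].
\]

\emph{The values of $X$ near $1$.} By goodness, RSW and FKG, an open path in $S$ joins $\Arm_0$ and $\Arm_2$ with probability at least $c_1=c_1(\kappa)$. Hence $\psi[X=1]\ge c_1$.

Now suppose that $\omega_S$ is such that $\psi[O_{j+1}\mid\omega_S]\le1/2$. Given $\omega_S$, each of the following decreasing events has probability at least $c(\kappa,n)$.
\begin{itemize}
\item $O_{j+1}$ fails, so that $\mathsf R_{j+1}$ is crossed radially by a dual path.
\item $\Arm_1$ and $\Arm_3$ occur.
\item A dual path runs along the outer strip of $\mathsf R_{j+1}\setminus\mathsf R_j$, prolonged to $\beta=2.5\kappa$. It is linked along the positive imaginary axis to a side-to-side dual crossing of $V_1$.
\item The same holds for the inner strip and $V_3$, with the link running along the negative imaginary axis, through the gap.
\end{itemize}
For the last two events we use RSW in regions at positive distance from $S\cup\Sigma$. Together the four events produce a dual path joining $\Arm_1$ and $\Arm_3$. By FKG and (P2), $X\le1-c_2$ for some $c_2=c_2(\kappa,n)>0$.

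For $y\in(1-c_2,1)$, consider the increasing event $E_y:=\{X>y\}$. On $E_y$ we have $\psi[O_{j+1}\mid\omega_S]>1/2$, and $O_j$ is determined by $\omega_S$. Therefore
\[
\psi[E_y]\ge c_1\qquad\text{and}\qquad\psi[E_y\setminus O_j]\le2\psi[O_{j+1}\setminus O_j]\le2/n .
\]

\emph{Closing the gap.} Let $O'$ be the existence of an open circuit around $-5i$ in the annulus of radii $30\kappa$ and $1$ centred at that point. Choose $\kappa$ so small that $\psi[O']\ge1-\theta/2$, and then $n\ge4/(\theta c_1)$. The increasing event $E=E_y\cap O_j\cap O'$ forces an open circuit around $0$ in $\mathbb A$. By FKG, $\psi[E\mid E_y]\ge1-\theta$, and so $\psi[G\mid E_y]\ge W-\theta$.

By \eqref{eq:cov}, and since each $\{X>y\}$ is increasing,
\[
\Cov_\psi(G,\Bin)\ge\int_0^1\Cov_\psi(G,\mathbf 1_{X>y})\,dy\ge c_1c_2\,(W-\theta-\psi[G])_+ .\qedhere
\]
\end{proof}

\subsection{Contraction}

\begin{proposition}\label{prop:minor}
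For every $\theta>0$ there exists $c_\theta>0$ such that, for $r$ large enough, there is an increasing function $u$ on $\cZ_r$ with $\gamma(u)\ge c_\theta$ and the following property. If $f$ is increasing on $\cZ_{100r}$, $\|f\|\le K_0$ and $\|T_{r,100r}f\|\ge\theta$, then $T_{r,100r}f-u$ is increasing.
\end{proposition}

\begin{proof}
Write $T=T_{r,100r}$. After rescaling and changing $\theta$, we may assume that $0\le f\le1$ and $\osc Tf\ge\theta$, and look for $u$ with $\gamma(u)\ge c_\theta\Delta(r)$.

For a barrier $\sigma$, the conditional mean of $f$ given $\sigma$ and the inner edges depends only on $\sigma$ and on whether $\Bin$ occurs. Let $J_\sigma$ be the difference between its two values, and set
\[
v_\sigma(\zeta):=\phi_\zeta[\Bin\mid\sigma],\qquad u_0(\zeta):=\phi\big[\mathbf 1_\cG\,v_{\omega_\Sigma}(\zeta)\big].
\]
Both functions are increasing in $\zeta$. Let $\zeta\le\zeta'$. The function $\phi_\zeta[f\mid\omega_\Sigma]$ is increasing in $\zeta$ and in $\omega_\Sigma$, so \eqref{eq:mix} gives
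\[
Tf(\zeta')-Tf(\zeta)\ge\phi_\zeta\big[\mathbf 1_\cG\,J_{\omega_\Sigma}\big(v_{\omega_\Sigma}(\zeta')-v_{\omega_\Sigma}(\zeta)\big)\big]\ge c\,\min_\sigma J_\sigma\cdot\big(u_0(\zeta')-u_0(\zeta)\big).
\]
We may thus take for $u$ a multiple of $u_0$, once we show that
\[
\text{(a)}\quad J_\sigma\ge c_\theta\text{ for every barrier }\sigma,\qquad\qquad\text{(b)}\quad\gamma(u_0)\ge c\Delta(r).
\]

\medskip\noindent\textbf{Proof of (a) for $q>1$.} Let $\psi=\phi[\,\cdot\mid\sigma]$. View $f$ as a function of the outer edges and of $\mathbf 1_{\Bin}$, and let $G$ be its value when this bit is set to $0$. By (P1), $G$ and $\Bin$ are independent given $\mathbf 1_{\Bout}$, and the two bits have odds ratio $q$. The latter implies that $\Cov(\Bin,\Bout)\ge(1-1/q)\Var(\Bin)\Var(\Bout)$. Hence
\[
J_\sigma\ge\frac{\Cov(G,\Bin)}{\Var(\Bin)}=\frac{\Cov(G,\Bout)\Cov(\Bin,\Bout)}{\Var(\Bin)\Var(\Bout)}\ge(1-1/q)\Cov(G,\Bout).
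\]
In the presence of an open or dual circuit in $\{15<|z|<37\}$ we have $G=f$. Exploring the innermost circuit gives $W-W^*\ge\osc T_{10r,100r}f\ge\osc Tf\ge\theta$. Lemma~\ref{lem:sens}, applied with $\theta/4$, proves (a).

\medskip\noindent\textbf{Proof of (b) for $q>1$.} Fix $\zeta\le\zeta'$ and a barrier $\sigma$, and let $\psi=\phi_\zeta[\,\cdot\mid\sigma]$. The density $w=d\phi_{\zeta'}/d\phi_\zeta$ is an increasing function of the boundary conditions induced on $\La_r$. Let $\bar w$ be its conditional expectation given the edges outside $\La_{2r}$. By \eqref{eq:mix}, $c\le\bar w\le C$. Replacing $\zeta$ by $\zeta'$ can only enlarge $\Bin$, so \eqref{eq:cov} gives
\[
v_\sigma(\zeta')-v_\sigma(\zeta)\ge\frac{\Cov_\psi(w,\Bin)}{\psi[w]}\ge c\,\Cov_\psi(\bar w,\Bin).
\]
Apply Lemma~\ref{lem:sens} to $\bar w/C$. Exploring the outermost circuit shows that $C(W-W^*)$ is at least the oscillation of the density of $\phi_{\zeta'}$ with respect to $\phi_\zeta$ on the edges outside $\La_{7r}$. This oscillation is at least $H(\zeta')-H(\zeta)$, where $H(\zeta):=\phi_\zeta[O]$ and $O$ is the existence of an open circuit in $\La_{14r}\setminus\La_{7r}$.

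Averaging over $\sigma$ with Lemma~\ref{lem:barrier}, we find for each $\eta>0$ a constant $c_\eta>0$ such that $u_1:=u_0/c_\eta-H$ satisfies $u_1(\zeta)\le u_1(\zeta')+\eta$ for all $\zeta\le\zeta'$. The function $\zeta'\mapsto\max_{\zeta\le\zeta'}u_1(\zeta)$ is increasing and within $\eta$ of $u_1$. By \eqref{eq:K0}, $\gamma(u_1)\ge-C\eta\Delta(r)$. On the other hand, exploring the circuit and using self-duality,
\[
\gamma(H)=2\phi[O]\big(\phi[\omega_e\mid O]-\tfrac12\big)\ge c\big(\phi^1_{\La_{14r},p_c}[\omega_e]-\tfrac12\big)\ge c\Delta(r).
\]
Taking $\eta$ to be a small constant proves (b).

\medskip\noindent\textbf{Proof of (a) for $q=1$.} Explore the interfaces starting on $\partial\La_{80r}$ until they leave $\La_{80r}\setminus\La_{40r}$. Let $\mathcal F$ be the unexplored component containing $\La_{40r}$, and reveal all edges outside $\mathcal F$. Either $\mathcal F$ is bounded by an open or dual circuit, or its boundary consists of alternating open and dual arcs, called petals, which meet on $\partial\La_{40r}$. Then $f$ depends only on which open petals $P_1,\dots,P_m$ are connected inside $\mathcal F$.

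The gain in $f$ from connecting all of them rather than none has mean at least $\osc T_{40r,100r}f\ge\theta$. By the half-plane three-arm estimate, for some $\eta=\eta(\theta)>0$ the endpoints of the petals are at mutual distances at least $\eta r$ with probability at least $1-\theta/4$; see \cite{Nol} or \cite[Section 3]{GPS13}. So, with probability at least $\theta/4$, the petals are separated in this way and the gain is at least $\theta/2$. As $m\le C/\eta$, there is then an index $i$ such that adding $P_{i+1}$ to the group $\{P_1,\dots,P_i\}$, with all other petals isolated, increases $f$ by at least $c\eta\theta$.

Given $\sigma$, use disjoint tubes in $\mathcal F$ to link $P_1,\dots,P_i$ to $\Arm_0$, the next dual petal to $\Arm_1$, the petal $P_{i+1}$ to $\Arm_2$, and all subsequent dual petals to $\Arm_3$. By goodness, RSW and FKG, this succeeds with probability at least $c(\eta)$. In that case $P_{i+1}$ belongs to the group if and only if $\Bin$ occurs, and (a) follows.

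\medskip\noindent\textbf{Proof of (b) for $q=1$.} Here $\gamma(u_0)=\frac12\phi[\cG,\ e\text{ is pivotal for }\Bin]$. By arm separation \cite{Kes,Nol}, with probability at least $c\Delta(r)$ the edge $e$ has four well-separated alternating arms landing near the midpoints of the sides of $\La_{4r}$. Given a barrier, they extend to join $\Arm_0,\dots,\Arm_3$ with probability at least $c$. By (P2), the edge $e$ is then pivotal.
\end{proof}

\begin{proposition}\label{prop:gap}
Let $f,\tilde f$ be increasing on $\cZ_R$, with $\|f\|,\|\tilde f\|\le1$ and $\gamma(f)=\gamma(\tilde f)$. Then $\|T_{r,R}(f-\tilde f)\|\le C(r/R)^c$ for all $1\le r\le R$.
\end{proposition}

\begin{proof}
Let $r_k=100^{-k}R$. We claim that there is a constant $n$ such that, provided $r_n$ is large enough, $T_{r_n,R}(f-\tilde f)$ is a difference of two increasing functions of norm at most $1/2$. These two functions have the same value of $\gamma$, so the claim can be iterated. Together with \eqref{eq:K0}, this gives the proposition.

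Set $\theta_1=1/(2K_0)$ and $\theta_2=c_{\theta_1}/K_0$. Starting from $f_0=f$ and $\tilde f_0=\tilde f$, we construct increasing functions $f_k,\tilde f_k$ on $\cZ_{r_k}$ such that
\[
T_{r_k,R}f-f_k=T_{r_k,R}\tilde f-\tilde f_k
\]
and this common difference is increasing. Oscillations of increasing functions add up, so $\|f_k\|,\|\tilde f_k\|\le K_0$. Write $T=T_{r_{k+1},r_k}$.

If $\|Tf_k\|,\|T\tilde f_k\|\le\theta_1$, stop. The images of these two functions at all smaller scales have norm at most $1/2$, as required.

Otherwise, Proposition~\ref{prop:minor} shows that the common value $\gamma(f_k)=\gamma(\tilde f_k)$ is at least $c_{\theta_1}$. By \eqref{eq:K0}, both $\|Tf_k\|$ and $\|T\tilde f_k\|$ are then at least $\theta_2$. Let $u$ be given by Proposition~\ref{prop:minor} for $\theta_2$, and set $f_{k+1}=Tf_k-u$ and $\tilde f_{k+1}=T\tilde f_k-u$.

Each such step decreases $\gamma(f_k)\in[0,K_0]$ by at least $c_{\theta_2}$. The procedure therefore stops within a bounded number of steps.
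\end{proof}

\subsection{Proof of Theorem~\ref{thm:ratio}}

\emph{The case $\psi=\phi$.} Let $g_R=\mathbf 1_{\cC(\La_R)}$. It is an increasing function on $\cZ_R$, and $\gamma(g_R)\asymp\Delta(R)$ by \eqref{eq:delta}. Set $a_R(D):=(\phi^D[g_R]-\phi[g_R])/\gamma(g_R)$, which is at most $C/\Delta(r)$ by Lemma~\ref{lem:norm}. For $f$ increasing on $\cZ_R$, apply Proposition~\ref{prop:gap} to $f$ and $\gamma(f)g_R/\gamma(g_R)$. This gives
\begin{equation}\label{eq:rank}
\big|\phi^D[f]-\phi[f]-a_R(D)\gamma(f)\big|\le C(r/R)^c\Delta(r,R)\osc f .
\end{equation}
Taking $f=T_{R,R'}g_{R'}$ yields $|a_{R'}(D)-a_R(D)|\le C(r/R)^c/\Delta(r)$ for $R'\ge R$. Hence $a_R(D)$ converges to a limit $a(D)\le C/\Delta(r)$, and \eqref{eq:rank} holds with $a(D)$ in place of $a_R(D)$.

\emph{General $\psi$.} We may assume that $R\ge16r$. Let $m=\sqrt{rR}$ and $f=\psi[F\mid\zeta_m]-\psi[F]$. This function is increasing, and $\osc f\le C\Delta(m,R)I_R(F)$ by Lemma~\ref{lem:norm}. On $\La_m$ we have $\psi=(1+w)\phi$, where $w$ is a function of $\zeta_m$ satisfying $|w|\le C\Delta(m,R)$ and $1+w\ge c$. Since $\phi[f+fw]=0$, Lemma~\ref{lem:norm} applied to $f$ and to $fw$ gives
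\[
\psi^D[F]-\psi[F]=\frac{\phi^D[f+fw]}{\phi^D[1+w]}=\phi^D[f]-\phi[f]+O\big(\Delta(r,m)\Delta(m,R)\osc f\big).
\]
The same holds for $D=\{e\}$ with $r=1$. Combining these two expansions with \eqref{eq:rank} at scale $m$, the total error is at most $C\big((r/m)^c+\Delta(m,R)\big)\Delta(r,R)I_R(F)$, as required.

\emph{Symmetry.} Let $s$ be a symmetry of $\Z^2$, and let $g_R^s$ be the image of $g_R$ under $s$. It is regular in $\La_{R/2}$ for large $R$. The estimate just proved gives $a(sD)\gamma(g_R^s)=a(D)\gamma(g_R)+o(\Delta(R))$ as $R\to\infty$. Comparing with the case $D=\{e\}$, we get $a(se)>0$ and $a(sD)=a(se)a(D)$. So $s\mapsto a(se)$ is a homomorphism into $(0,\infty)$. It is trivial, because the symmetry group is generated by reflections.

\emph{Discs.} By symmetry, we may assume that the disc $D$ of radius $\rho\ge8$ is centred in $[0,1]^2$, so that it contains $\La_{\rho/2}$. Lemmas~\ref{lem:norm} and~\ref{lem:onesided} give
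\[
\gamma(g_R)\le C\Delta(\rho)I_{\rho/4}(g_R)\le C\Delta(\rho)\big(\phi^D[g_R]-\phi[g_R]\big).
\]
Hence $a(D)\ge c/\Delta(\rho)$.\qed

\section{Changing the scale of the perturbation}\label{sec:scale}

\subsection{Setting}

Fix $A\ge1$; constants may now depend on $A$. Let $p\ge p_c$, and let $N\le AL(p)$ be large. Set $t=(p-p_c)/(p_c(1-p))$, so that raising the weight of an edge $e'$ from $p_c$ to $p$ reweights the measure by $1+t\omega_{e'}$. By \eqref{eq:delta} and \eqref{eq:L}, there is $c_*\in(0,1)$ such that
\begin{equation}\label{eq:small}
t\rho^2\Delta(\rho)\le C(\rho/N)^{c_*}\qquad\text{for }1\le\rho\le N .
\end{equation}

\paragraph{Test events.} Fix finitely many quads. Let $F_d$ be the event that, for each of them, some open path stays within distance $d$ of the quad and has its endpoints within distance $d$ of its left and right sides. A single vertex counts as a path.

Given disjoint boxes of diameter at most $d'$, define an event $G$ as follows. A configuration $\omega$ is in $G$ if some $\omega'\in F_d$ agrees with $\omega$ outside the boxes, and induces on the boundary of each box a partition at least as fine as that induced by $\omega$. Then $G$ is regular in each box. Rerouting paths inside the boxes shows that
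\begin{equation}\label{eq:reg}
F_d\subset G\subset F_{d+d'} .
\end{equation}

\paragraph{Clouds.} For $\rho\ge8$, let $\bar a(\rho)\asymp1/\Delta(\rho)$ be the mean of $a(D)$ for a disc $D$ with centre uniform in $[0,1]^2$ and radius uniform in $[\rho,2\rho]$. The \emph{cloud} $\cP(\rho,m)$ is the Poisson process of discs with radii uniform in $[\rho,2\rho]$ and centres of intensity $m/\bar a(\rho)$. We call $m$ its \emph{charge}. Charges add under superposition. If the discs of $\cP(\rho,m)$ are enlarged to radii at most $\rho'\le100\rho$, they can be covered by a copy of $\cP(\rho',Cm)$.

The \emph{shift} is the operation of raising all weights from $p_c$ to $p$. We give it charge $t$.

\paragraph{Scales.} Set $\epsilon=c_*/40$ and
\[
x_j=\exp(-(1+\epsilon)^j),\qquad\rho_j=Nx_j,\qquad J=\max\{j:\rho_j\ge8\}.
\]
For $j<J$, a \emph{perturbation of level $j$} is a superposition of clouds with radii in $[\rho_{j+2},128\rho_{j+1}]$. For $j=J-1$ we also allow the shift. For a closed set $U$ with bounded complement, write
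\[
\Phi(U,\cA;d)=\E\,\phi^{U\cup\cA}[F_d]\quad\text{if $\cA$ consists of clouds},\qquad\Phi(U,\text{shift};d)=\phi_p^U[F_d].
\]

\subsection{One exchange}

\begin{lemma}\label{lem:step}
There is a constant $j_*$ such that the following holds for $j_*\le j<J$. Let $\cA,\cA'$ be perturbations of level $j$, not both the shift, with charges $m,m'\le2t$. Let $U^+$ be the $4\rho_j$-neighbourhood of $U$. Then
\[
\Phi(U,\cA;d)\le\E\,\Phi\big(U^+\cup\cP(24\rho_j,m^*),\,\cA';\,d+Nx_j^{1/2}\big),
\]
where $m^*=C(m-m')_++Cx_j^c(m+m')$. If $\cA$ consists of clouds and $\cA'$ is empty, the same holds with $\phi_p$ in place of $\phi$.
\end{lemma}

\begin{proof}
Let $R=\rho_j$ and $b=\max(1,\lfloor\rho_{j+2}/8\rfloor)$, so that $R/b\le Cx_j^{-3\epsilon}$. Tile the plane by lattice squares of side $b$, called cells, each labelled by its lower left corner $x$. A disc belongs to the cell containing its centre. The shift occurs only when $b=1$, and each cell then owns two edges. Take an independent cloud $\cP(10R,m_0)$ of \emph{sprinkles}, with $m_0$ to be chosen.

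\emph{The procedure.} Only finitely many cells matter, since $U$ has bounded complement. We treat them one at a time. A cell is \emph{bad} if the square $\La_{2R}(x)$ meets $U$ or a sprinkle of an earlier cell, and \emph{good} otherwise. When treating a cell, we add its part of $\cA'$ and its sprinkles. If it is good, we also remove its part of $\cA$.

At the end, what remains of $\cA$ lies within distance $4R$ of $U$ or of a sprinkle. The sprinkles enlarged by $4R$ are covered by $\cP(24R,Cm_0)$. The final measure is therefore dominated by the one in the statement, with $m^*=Cm_0$.

Split the cells into at most $C(R/b)^2$ classes such that the boxes $\La_{2R}(x)$ of each class are disjoint, and treat the classes in turn. At the start of each class, replace the current test event by the event $G$ of \eqref{eq:reg}. The total increase of $d$ is at most $CR(R/b)^2\le Nx_j^{1/2}$. It remains to show that treating a cell does not decrease the averaged probability of $G$. This is clear for bad cells.

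\emph{Treating a good cell.} Take $x=0$. Condition on the earlier sprinkles, and on all discs of $\cA$ and $\cA'$ that do not meet $\La_{2R}$. Let $\psi$ be the resulting measure, with the shift, if any, switched off in $\La_{2R}$. Thus $\psi$ has weight $p_c$ throughout $\La_{2R}$. Set
\[
\Theta:=\psi^{\La_{3R}}[G]-\psi[G],\qquad\Gamma:=\psi^e[G]-\psi[G].
\]
Lemmas~\ref{lem:norm} and~\ref{lem:onesided} give $I_R(G)\le C\Theta$ and $0\le\Gamma\le C\Delta(R)\Theta$.

Ignore for now the sprinkles of the current cell. Both before and after treating the cell, the averaged measure is a mixture of measures $\psi^V$, where $V\subset\La_{3R}$ is a union of defects. The defects are the discs meeting $\La_{2R}$, and single edges coming from the shift. Indeed, expanding $\prod(1+t\omega_{e'})$ writes the shifted measure as a mixture in which $V$ has weight proportional to $t^{|V|}\psi[V\text{ open}]$. The total intensity of defects is at most
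\[
\nu:=C(m+m')R^2\Delta(b).
\]
By \eqref{eq:delta}, \eqref{eq:small} and the choice of $\epsilon$, the number $\nu$ is small, and
\[
\frac{\nu^2}{b^2(m+m')\Delta(R)}\le C\,tR^2\Delta(R)\,(R/b)^6\le Cx_j^{c_*/2}.
\]
Every $\psi^V[G]$ lies in $[\psi[G],\psi[G]+\Theta]$. The averaged probability of $G$ is therefore
\[
\psi[G]+\int\big(\psi^D[G]-\psi[G]\big)\,\mu(dD)+O(\nu^2\Theta).
\]
Here $\mu$ is the Poisson intensity on discs, and it gives mass $t\psi[\omega_{e'}]$ to each shifted edge $e'$.

The contributions of the other cells to this integral are the same before and after. By Theorem~\ref{thm:ratio} and the definition of $\bar a$, a cloud of charge $\tilde m$ contributes in the current cell
\[
b^2\tilde m\,\big(\Gamma+O(x_j^c\Delta(R)\Theta)\big).
\]
The same formula holds for the shift with $\tilde m=t$, since each of the two edges has $a=1$ and $\psi[\omega_{e'}]=\frac12+O(\Delta(R))$. Exchanging $\cA$ for $\cA'$ in the cell thus decreases the probability of $G$ by at most
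\begin{equation}\label{eq:loss}
Cb^2\Delta(R)\,\Theta\,\big((m-m')_++x_j^c(m+m')\big).
\end{equation}

The cell contains a sprinkle with probability at least $cb^2m_0\Delta(R)$, and any such sprinkle covers $\La_{3R}$. It raises the averaged probability of $G$ from at most $\psi[G]+C\nu\Theta$ to at least $\psi[G]+\Theta$. This gain exceeds \eqref{eq:loss} when $m_0$ is a large multiple of $(m-m')_++x_j^c(m+m')$.

For the last assertion, $\psi$ has weight $p$ in $\La_{2R}$, and $2R\le L(p)$ if $j_*$ is large. Lemma~\ref{lem:norm} bounds the contribution of the cell by $Cb^2m\Delta(R)\Theta$. So \eqref{eq:loss} holds with $m'=0$, and the rest of the proof is unchanged.
\end{proof}

\subsection{From edges to macroscopic discs and back}

Let $U_M=\{|z|\ge MN\}$. For a large constant $C_1$, and with $c$ the exponent in Lemma~\ref{lem:step}, set
\[
\cO_k:=\cP(\rho_{k+1},t)\cup\cP(24\rho_k,C_1x_k^ct).
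\]

\begin{proposition}\label{prop:updown}
Fix $d>0$ and $M\ge10$. There exist $\varepsilon_k\to0$, independent of $p$, $N$ and the quads, such that for $k$ large and $N$ large enough in terms of $k$,
\begin{align}
\phi_p[F_0]&\le\E\,\phi^{U_{M-1}\cup\cO_k}[F_{dN}],\label{eq:up}\\
\E\,\phi^{U_{M-2}\cup\cO_k}[F_0]&\le\phi_p^{U_{M-3}}[F_{dN}]+\varepsilon_k.\label{eq:down}
\end{align}
\end{proposition}

\begin{proof}
Choose $j_0\ge j_*$ so large that $\sum_{j\ge j_0}x_j^{1/2}\le\min(d,1)/10$, and take $k>j_0$. This choice ensures that, in the steps below, the test event is relaxed by at most $dN$ and the set $U_M$ grows by at most $N$.

\emph{Going up.} Start from $\phi_p[F_0]\le\phi_p^{U_M}[F_0]$. Lemma~\ref{lem:step} at level $J-1$ replaces the shift by $\cO_{J-1}$. For $j=J-2,\dots,k$, apply it with $\cA=\cO_{j+1}$ and $\cA'=\cP(\rho_{j+1},t)$. The new cloud has charge at most $C(C_1x_{j+1}^c+3x_j^c)t$. This is at most $C_1x_j^ct$ for large $C_1$ and $k$, because $x_{j+1}/x_j\to0$. So each step replaces $\cO_{j+1}$ by $\cO_j$, and \eqref{eq:up} follows.

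\emph{Going down.} Condition on the second cloud of $\cO_k$ and include it in $U$. For $j=k,\dots,J-1$, apply Lemma~\ref{lem:step} with $\cA=\cP(\rho_{j+1},t)$ and $\cA'=\cP(\rho_{j+2},t)$, except that $\cA'$ is the shift at the last step. Each time, condition on the new cloud and include it in $U$. We end with the measure $\phi_p$ together with independent \emph{error clouds} indexed by $j\in[k,J-1]$. Those of index $j$ have total charge at most $Cx_j^ct$, and their discs have been enlarged by at most $4\sum_{i\ge j}\rho_i\le8\rho_j$.

\emph{Removing the errors.} For $j=J-2,\dots,j_0$, apply the last assertion of Lemma~\ref{lem:step}. Take for $\cA$ a cloud covering the error discs of index $j+1$, and include all other error discs in $U$. The cloud produced is given index $j$.

During this phase, discs of index $j$ are enlarged by at most a further $8\rho_j$. When their turn comes they have radii at most $64\rho_j$, so they are covered by a cloud $\cP(64\rho_j,m_j)$, which is a perturbation of level $j-1$. The charges satisfy $m_j\le C(m_{j+1}+\mathbf 1_{j\ge k}\,x_j^ct)$. Hence
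\[
m_j\le\eta_kt\quad\text{for all }j\ge j_0,\qquad\text{where}\quad\eta_k:=\sum_{i\ge k}C^{i+1}x_i^c\xrightarrow[k\to\infty]{}0 .
\]
In particular the hypothesis of the lemma on the charges holds for large $k$.

Only $\cP(64\rho_{j_0},m_{j_0})$ now remains. By \eqref{eq:small}, the expected number of its discs meeting $\{|z|\le MN\}$ is at most $CM^2x_{j_0}^{-2}\eta_k=:\varepsilon_k$. This proves \eqref{eq:down}.
\end{proof}

\section{Rotational invariance and the scaling limit: proofs of Theorems~\ref{thm:main} and~\ref{thm:limit}}\label{sec:proofs}

\subsection{Comparing two lattices}

Consider sequences $p_n\ge p_c$ and $\mathbb L_n=N_n^{-1}e^{i\alpha_n}\Z^2$, with $N_n\to\infty$ and $N_n\le AL(p_n)$. Let $p_n'$ and $\mathbb L_n'$ be a second pair of such sequences. Define $t_n$ and $t_n'$ as in Section~\ref{sec:scale}.

\begin{proposition}\label{prop:compare}
Suppose that $\phi_{p_c,\mathbb L_n}$ and $\phi_{p_c,\mathbb L'_n}$ converge to the same law $\mu$. Suppose also that, for every $x\in\{x_j,24x_j:j\ge0\}$, the sequences $t_nN_n^2/\bar a(xN_n)$ and $t_n'N_n'^2/\bar a(xN_n')$ have the same finite limit. If $\phi_{p_n,\mathbb L_n}$ and $\phi_{p'_n,\mathbb L'_n}$ converge, then their limits are equal.
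\end{proposition}

\begin{proof}
We work in rescaled coordinates, and write $\phi_n$ and $\phi_n'$ for the two critical measures. Fix a finite family $\mathbf Q$ of quads, and let $\cC(\mathbf Q)$ be the event that all of them are crossed. We claim that, for $h>0$,
\begin{equation}\label{eq:goal}
\limsup_{n\to\infty}\Big(\phi_{p_n,\mathbb L_n}[\cC(\mathbf Q)]-\phi_{p_n',\mathbb L_n'}[\cC(\mathbf Q^h)]\Big)\le0 .
\end{equation}
Applying this to continuity quads and letting $h\to0$ shows that the first limit gives $\cC(\mathbf Q)$ at most the same probability as the second. By symmetry the two probabilities are equal. These events form a generating $\pi$-system, so the proposition follows.

To prove \eqref{eq:goal}, choose $h'\in(0,h)$ such that the quads of $\mathbf Q^{h'}$ give continuity sets for $\mu$. Choose $d$ so small that $F_{2d}(\mathbf Q)\subset\cC(\mathbf Q^{h'})$ and $F_d(\mathbf Q^{h'})\subset\cC(\mathbf Q^h)$. Take $M$ large, then $k$ large, and let $0<\eta<x_k$.

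Let $S$ be a fixed finite family of discs of radii at most $48x_k$, and let $S^\eta$ be obtained by increasing each radius by $\eta$. Let $E$ be an intersection of finitely many quad-crossing events that forces an open circuit in each annulus between a disc of $S$ and its enlargement, and one in $\{M-2<|z|<M-1\}$. We choose these quads inside the annuli and giving continuity sets for $\mu$. By RSW and FKG, $\mu[E]>0$. For large $n$, we claim that
\begin{equation}\label{eq:sandwich}
\phi_n^{U_{M-1}\cup S}[F_d(\mathbf Q)]\le\phi_n[\cC(\mathbf Q^{h'})\mid E],\qquad
\phi_n'[\cC(\mathbf Q^{h'})\mid E]\le(\phi_n')^{U_{M-2}\cup S^\eta}[\cC(\mathbf Q^{h'})].
\end{equation}

The second inequality holds because $E$ depends only on the edges of $U_{M-2}\cup S^\eta$. For the first, explore the innermost circuit around each disc and the outermost circuit in the large annulus. Let $Y\supset U_{M-1}\cup S$ be the revealed region, a union of Jordan domains. Two of these domains that meet and are not nested have intersecting boundaries. The boundary conditions induced outside $Y$ are therefore those of $\phi_n^Y$. Hence, given $E$, the configuration $\omega\cup Y$ dominates $\phi_n^{U_{M-1}\cup S}$. A path of $\omega\cup Y$ near the quads can be rerouted along the circuits bounding the maximal domains that it meets. This moves it by at most $100x_k\le d$, which proves \eqref{eq:sandwich}.

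The two conditional probabilities in \eqref{eq:sandwich} have the same limit. Now let $S$ be random. By hypothesis, along both sequences the discs of $\cO_k$ meeting $\{|z|\le M\}$ converge in total variation to the same Poisson process. This is where we use that clouds are rotationally invariant. The radii have a density, so increasing them by $\eta$ changes the law of this process by $o(1)$ in total variation as $\eta\to0$. Fatou's lemma therefore gives
\[
\limsup_n\E\,\phi_n^{U_{M-1}\cup\cO_k}[F_d(\mathbf Q)]\le\liminf_n\E\,(\phi_n')^{U_{M-2}\cup\cO_k}[\cC(\mathbf Q^{h'})].
\]
Apply \eqref{eq:up} to the left-hand side and \eqref{eq:down} to the right-hand side, and let $k\to\infty$. This gives \eqref{eq:goal}, except that the second measure is wired on $U_{M-3}$.

Since $p_n'\ge p_c$, an open circuit separates the quads from $U_{M-3}$ with probability tending to $1$ as $M\to\infty$, uniformly in $n$. Exploring it shows that the wiring increases the probability by $o(1)$ as $M\to\infty$. This proves \eqref{eq:goal}.
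\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

By compactness, it suffices to consider sequences $\delta_n\to0$, $p_n$ and $\alpha_n\to\alpha$ along which both laws converge, and to show that the limits agree. We may also assume that $\phi_{p_c,\delta_n\Z^2}$ converges. Its limit is rotationally invariant by \cite[Theorem 1.2]{DKKMO}, so $\phi_{p_c,e^{i\alpha_n}\delta_n\Z^2}$ has the same limit.

Suppose first that $\delta_nL(p_n)\to0$ along a subsequence. By \eqref{eq:L} and duality, along a further subsequence either each quad is crossed with probability tending to $1$ on both lattices, or each is crossed with probability tending to $0$. The limits then agree.

Otherwise $N_n:=1/\delta_n\le AL(p_n)$ for some $A$. If $p_n\ge p_c$ along a subsequence, apply Proposition~\ref{prop:compare} with $p_n'=p_n$ and $N_n'=N_n$. The two sequences in its hypothesis are identical and bounded by \eqref{eq:small}, so they converge after a diagonal extraction.

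If $p_n<p_c$, apply the same argument to the dual configurations. A quad is crossed if and only if there is no dual crossing between its other two sides, up to a vanishing deformation of the quad. The limit of the dual law therefore determines the joint probabilities that continuity quads are not crossed, and hence the limit of the primal law.\qed

\subsection{Proof of Theorem~\ref{thm:limit}}

We first show that, for $x\in(0,1]$, the ratio $\bar a(xN)/\bar a(N)$ converges as $N\to\infty$. Take $M$ large and such that crossing $[-M,M]^2$ is a continuity set for the critical limit. Let $g=g_{MN}$. Let $\mathsf A_N(x)$ be the mean of $\phi^D[g]-\phi[g]$ over the random disc defining $\bar a(xN)$. By \eqref{eq:rank} and \eqref{eq:delta},
\[
\mathsf A_N(x)=\bar a(xN)\,\gamma(g)\,\big(1+O(M^{-c})\big).
\]
Let $D_y$ be a disc of radius $yN$ centred in $[0,1]^2$. For $y<y'<M/2$, the argument of \eqref{eq:sandwich} gives $\phi^{D_y}[g]\le\phi[g\mid E]\le\phi^{D_{y'}}[g]$, with $E$ forcing a circuit between the two discs. The middle term converges by hypothesis. Hence $\phi^{D_y}[g]$ converges for all but countably many $y$, and $\mathsf A_N(x)$ converges by dominated convergence. Its limit is positive by \eqref{eq:delta}. Taking the ratio $\mathsf A_N(x)/\mathsf A_N(1)$ and letting $M\to\infty$ proves the assertion.

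The limit of $\bar a(xN)/\bar a(N)$ is multiplicative in $x$. By \eqref{eq:delta}, it lies between $cx^{2-c}$ and $Cx^c$ for $x\le1$. It therefore equals $x^\iota$ for some $\iota\in(0,2)$ and all $x>0$.

Set $s(\delta)=\delta^2\bar a(1/\delta)$ and $N=1/\delta$. If $p\ge p_c$ and $(p-p_c)/s(\delta)\to\lambda$, then $N\le AL(p)$ for some $A$, by \eqref{eq:delta} and \eqref{eq:L}. Moreover
\[
\frac{tN^2}{\bar a(xN)}\longrightarrow\frac{\lambda x^{-\iota}}{p_c(1-p_c)} .
\]
By Proposition~\ref{prop:compare}, all subsequential limits with this $\lambda$ coincide. For $\lambda=0$, the limit is the critical one. The case $p<p_c$ follows by duality, since the dual parameter satisfies $p^*-p_c\sim p_c-p$.

Rotational invariance is Theorem~\ref{thm:main}. The scaling rule follows from $s(\delta)/s(x\delta)\to x^{\iota-2}$. Finally, if $\lambda\ne0$ then $L(p)\asymp1/\delta$. By \eqref{eq:L}, crossing probabilities of large squares then tend to $0$ or $1$ under $\mu_\lambda$, whereas they stay bounded away from $0$ and $1$ under $\mu_0$.\qed

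\section{Consequences of Theorem~\ref{thm:main}: the Wulff crystal}\label{sec:wulff}

\begin{proof}[Proof of Corollary~\ref{cor:wulff}]
Let $p<p_c$ be close to $p_c$. Measure lengths in units of $L(p)$, so that $\tau:=L(p)\tau_p$ is the decay rate per unit length. Let $B(x,s)$ denote Euclidean discs, and let $m=\min_{|u|=1}\tau(u)$. We have $m\ge c$ by \eqref{eq:L}. Since $\tau$ is a norm with the symmetries of $\Z^2$, we also have $\tau(x)\le2m|x|$.

Concatenating connections by FKG, and gluing them with circuits of radius between $1$ and $2$, gives
\begin{equation}\label{eq:super}
\phi_p[B(x,1)\lra B(y,1)]\le Ce^{-\tau(y-x)}.
\end{equation}
Fix $\eta\in(0,1)$ and $n$ large in terms of $\eta$. Let $n'=(1+\eta)n$, $\mathsf E=\{B(0,1)\lra\partial B(0,n)\}$ and $P=\phi_p[\mathsf E]$. By RSW and FKG, $P\ge c(n)>0$ uniformly in $p$.

\emph{Step 1: $\phi^1_{B(0,n'),p}[\mathsf E]\le2P$.} As $p<p_c$, dual circuits exist in annuli of ratio $2$ with probability at least $c$, at all scales and for all boundary conditions. Exploring such a circuit shows that the exponential bound in \eqref{eq:L} also holds, up to a constant, with wired boundary conditions on $\La_{4n}$.

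Cover the circle of radius $(1+\eta/2)n$ by boxes of size $c\eta n$. For large $n$, a union bound shows that, given any configuration in $B(0,n)$, with probability at least $1/2$ no open path connects $B(0,n)$ to $\partial B(0,n')$. On this event, explore the cluster of the boundary. The remaining measure is dominated by $\phi_p$, which proves the claim.

\emph{Step 2: $P\ge cn^{-2}e^{-m(n'+2)}$.} Consider an open path from $0$ to distance greater than $k(n'+2)$. Set $y_0=0$. Let $y_{i+1}$ be a point of a fixed sublattice of spacing about $1/2$ that is closest to the first vertex after the last visit of the path to $B(y_i,n')$.

For each $i<k$, the disc $B(y_i,1)$ is connected to $\partial B(y_i,n)$ by a path avoiding $\bigcup_{l<i}B(y_l,n')$. The events with indices larger than $i$ are determined outside $B(y_i,n')$. By Step 1, for a given sequence $(y_i)$ all these events occur with probability at most $(2P)^k$. There are at most $(Cn^2)^k$ sequences. Letting $k\to\infty$ gives $e^{-m(n'+2)}\le Cn^2P$.

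\emph{Step 3: all directions.} By a union bound over the endpoint of the connection in $\mathsf E$, there is a unit vector $u$ such that the rectangle $\{1\le\langle z,u\rangle\le n-1,\ |\langle z,u^\perp\rangle|\le n\}$ is crossed in direction $u$ with probability at least $cP/n$. This probability is bounded below uniformly in $p$.

Apply Theorem~\ref{thm:main} with $\delta=1/L(p)$. For $p$ close enough to $p_c$ and for \emph{every} unit vector $u$, the rectangle $\{2\le\langle z,u\rangle\le n-2,\ |\langle z,u^\perp\rangle|\le n+1\}$ is then crossed in direction $u$ with probability at least $cP/(2n)$.

Hence there are points $x,y$ with $\langle y-x,u\rangle\ge n-6$ and $\phi_p[B(x,1)\lra B(y,1)]\ge cP/n^3$. By \eqref{eq:super} and Step 2, and since $m\ge c$ and $n$ is large,
\[
\tau(y-x)\le m(n'+2)+C\log n\le(1+2\eta)\,m\,(n-6).
\]
The vector $z=(y-x)/\langle y-x,u\rangle$ therefore satisfies $\langle z,u\rangle=1$ and $m|z|\le\tau(z)\le(1+2\eta)m$. It follows that $|z-u|\le C\sqrt\eta$, and so
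\[
\tau(u)\le\tau(z)+2m|z-u|\le(1+C\sqrt\eta)\,m .
\]
As $u$ and $\eta$ are arbitrary, the proof is complete.
\end{proof}

\end{document}
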